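# Quasi-periodic homogenization for non-reversible walks and diffusions

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove homogenization for random walks on $\mathbb Z^d$ and diffusions on $\mathbb R^d$, $d\ge2$, in analytic quasi-periodic media with one phase and a frequency vector from an explicit set of full measure. The drift need not be small, a gradient or divergence free. We show that the environment seen from the walk has a unique invariant probability measure, with a strictly positive analytic density, and we solve the Poisson equation for every analytic right-hand side. There is no spectral gap. We replace it by a quantitative maximum principle and a spanning forest estimate for determinants at complex phases. For every phase we obtain a law of large numbers with deterministic velocity and an invariance principle with non-degenerate covariance. Homogenization of the parabolic equation with drift $\varepsilon^{-1}b(\varepsilon^{-1}\cdot)$ follows.

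## 1 Introduction

Homogenization replaces a medium with fine structure by a uniform medium with the same large-scale transport. In probabilistic terms, it asks for a central limit theorem for a particle moving in the medium. For periodic media this is classical and holds for drifts of any size [BLP]. The simplest media beyond the periodic ones are quasi-periodic. They arise when waves with incommensurate periods are superposed.

Kremp and Perkowski [KP] extend the periodic theory to distributional drifts, for which the invariant measure is not known in advance. They use a strict maximum principle and Doeblin's theorem to obtain a positive invariant density and a spectral gap. They then solve the Poisson equation with the drift as right-hand side and apply the martingale central limit theorem. In this work we carry that scheme over to quasi-periodic media, where the spectral gap is lost.

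Outside the periodic setting, general results rely on structure that provides an invariant measure. Examples are reversibility [Ko, KV], a divergence-free drift [KT, CWY] and a vanishing drift [La]. Bounded correctors for almost periodic operators in divergence form are constructed in [AGK]. For general drifts, ergodicity and ellipticity do not even imply a deterministic velocity [BZZ]. The invariance principles of [BK, SZ] assume small, isotropic disorder with independence at large distances. The recent zero–one law [OA] also uses finite-range dependence, which a quasi-periodic medium does not have.

The closest earlier results concern one space dimension. For smooth quasi-periodic environments with Diophantine frequencies, Sinai [Si] constructed an absolutely continuous invariant measure and Alili [Al] proved limit theorems, see also [CG]. Bounded jumps and strips are treated in [Br, DG]. For Liouville frequencies the walk can behave erratically [DFS]. These works use the potential of a one-dimensional walk or its transfer matrices, neither of which is available for $d\ge2$. We know of no earlier central limit theorem for general multidimensional quasi-periodic drifts of arbitrary size.

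To be precise, fix a frequency vector $\omega\in\mathbb R^d$ and a phase $\theta\in\mathbb T=\mathbb R/\mathbb Z$. We study the walk on $\mathbb Z^d$ with
$$
\mathbb P(X_{k+1}=x+z\mid X_k=x)=p_z(\theta+x\cdot\omega),\tag{1.1}
$$
and the diffusion
$$
dX_t=b(X_t,\theta+X_t\cdot\omega)\,dt+\varsigma\,dB_t,\tag{1.2}
$$
where $b$ is periodic in its first variable. The coefficients are analytic in the phase. Under a Diophantine condition satisfied by almost every $\omega$, we prove in Theorem 7.2 that, for every $\theta$,
$$
\Big(\frac1{\sqrt n}(X_{nt}-X_0-ntv)\Big)_{t\in[0,T]}\Rightarrow(\sqrt D\,B_t)_{t\in[0,T]}.\tag{1.3}
$$
The vector $v$ and the positive definite matrix $D$ do not depend on $\theta$. For instance, (1.3) holds for Brownian motion with the drift
$$
\sum_{j=1}^{d+1}a_j\cos(2\pi k_j\cdot x+\phi_j)
$$
for almost all wave vectors $k_j\in\mathbb R^d$, all amplitudes $a_j\in\mathbb R^d$ and all $\phi_j$.

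Besides the scheme of [KP], we borrow several ideas. Comparing a lower bound on a determinant with upper bounds on its minors is the method of non-perturbative localization [Ji, BG]. Moving the phase into the complex plane goes back to Herman [He] and is central to Avila's theory [Av]. We use the all-minors matrix-tree theorem [Ch], and limits of normalized determinants as in the theory of tree entropy [Ly]. The diffusion is reduced to a lattice chain by Nummelin's splitting [Nu]. The new observation is that, for a Markov generator, a complex shift of size $\eta$ costs only $O(\eta^2)$ per site in the logarithm of the determinant. Together with the maximum principle, this forces correctors to be analytic.

Section 2 contains the assumptions and the strategy. Section 3 proves the quantitative maximum principle and Section 4 the determinant estimate. Section 5 combines them to control the resolvent. In Section 6 we construct the invariant density and solve the Poisson equation. Section 7 proves (1.3) and the homogenization result for the PDE.

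## 2 Preliminaries

This section states the assumptions, puts both models into one framework and introduces the matrices used later. Its three lemmas are proved in Appendix A.

We write $\|s\|_{\mathbb T}$ for the distance from $s$ to $\mathbb Z$ and $\mathbf e_1,\dots,\mathbf e_d$ for the unit vectors. We set $e_k(\theta)=e^{2\pi ik\theta}$ and denote Fourier coefficients by $\hat f(k)$. The norm of $L^2(\mathbb T)$ with Lebesgue measure is $\|\cdot\|_2$. Constants $c,C>0$ may change from line to line. They never depend on the phase or on the parameters $\lambda,n,j,k$ below.

**Assumption 2.1.** The numbers $1,\omega_1,\dots,\omega_d$ are rationally independent, and there are $\gamma>0$ and $\tau\in(0,1)$ such that
$$
\max_{i}\|k\omega_i\|_{\mathbb T}\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\mathbb Z\setminus\{0\}.
$$

For $d\ge2$, the Borel–Cantelli lemma shows that almost every $\omega$ satisfies this, with any $\tau\in(1/d,1)$. We use the inequality only through the following standard transference statement.

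**Lemma 2.2.** There is $\sigma\in(0,1)$ with the following property. For every arc $S\subset\mathbb T$ of length $\epsilon\le1/2$ and every $\theta$, there is $z\in\mathbb Z^d$ with $|z|_1\le C\epsilon^{-\sigma}$ and $\theta+z\cdot\omega\in S$.

**Assumption 2.3.**

- In (1.1), the steps lie in a finite set $\mathcal E\subset\mathbb Z^d$ containing all $\pm\mathbf e_i$. The functions $p_z:\mathbb T\to(0,1)$, $z\in\mathcal E$, are real analytic and sum to one.
- In (1.2), $\varsigma$ is an invertible matrix and $b:\mathbb T^d\times\mathbb T\to\mathbb R^d$ is measurable. The functions $b(x,\cdot)$ extend holomorphically to a common strip around the real axis and are uniformly bounded there.

Equation (1.2) has a unique weak solution by Girsanov's theorem. Assumptions 2.1 and 2.3 are in force throughout.

**Definition 2.4.** Let $(p_{z,t}(\theta))_{z\in\mathbb Z^d,\,t\in\{1,2,\dots\}}$ be a probability distribution for each $\theta\in\mathbb T$, and put $p_z=\sum_tp_{z,t}$. We call this kernel *admissible* if there are $h,K>0$ with $Kh^2\le1/2$, a constant $\kappa\in(0,1)$, an integer $t_0$ and summable numbers $m_z\ge0$ such that:

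- **(A1)** each $p_{z,t}$ is holomorphic near the strip $|\operatorname{Im}\zeta|\le h$, and $|p_{z,t}(\zeta)|\le Ce^{-c(|z|+t)}$ on this strip;
- **(A2)** $p_{\pm\mathbf e_i,t_0}\ge\kappa$ on $\mathbb T$ for all $i$;
- **(A3)** $|p_z(\theta+i\eta)|\le p_z(\theta)^{1-K\eta^2}m_z^{K\eta^2}$ for $\theta\in\mathbb T$ and $|\eta|\le h$.

The associated chain $(Z_k,T_k)_{k\ge0}$ has increments satisfying
$$
\mathbb P\big(Z_{k+1}-Z_k=z,\ T_{k+1}-T_k=t\ \big|\ Z_i,T_i,\ i\le k\big)=p_{z,t}(\Theta_k),\qquad\Theta_k=\theta+Z_k\cdot\omega.\tag{2.1}
$$

**Lemma 2.5.** In both models there are integer times $T_0<T_1<\dots$, on an enlarged probability space, such that $Z_k=\lfloor X_{T_k}\rfloor$ and $T_k$ satisfy (2.1) for an admissible kernel. The kernel does not depend on $\theta$ or $X_0$. For the walk, $T_k=k$. For the diffusion, $T_0$ and the gaps $T_{k+1}-T_k$ are geometric with a fixed parameter.

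From now on we fix an admissible kernel. The phases $(\Theta_k)$ form a Markov chain on $\mathbb T$ with transition operator $P=\sum_zp_zU_z$, where $U_zf=f(\cdot+z\cdot\omega)$. Its law started from $\theta$ is $\mathbb P_\theta$. For $|\eta|\le h$ we set
$$
A=1-P=\sum_zp_z(1-U_z),\qquad A_\eta=\sum_zp_z(\cdot+i\eta)(1-U_z).
$$
By (A1), the matrix entries in the basis $(e_k)$ satisfy
$$
|A_{kl}|\le Ce^{-2\pi h|k-l|},\qquad(A_\eta)_{kl}=e^{-2\pi\eta(k-l)}A_{kl}.\tag{2.2}
$$

Throughout, $\lambda\in(0,1]$. For $f$ with mean zero, let
$$
R_\lambda f=(\lambda+A)f-\int_{\mathbb T}(\lambda+A)f.
$$
Let $\mathcal T_n$ be the span of the $e_k$ with $1\le|k|\le n$. For $j\in\mathbb Z$, define the weight $W_j^\eta$ by $W_j^\eta e_k=e^{-2\pi\eta|k-j|}e_k$.

We use two finite-dimensional versions of $\lambda+A_\eta$, for $|\eta|\le h/2$. The first lives in Fourier space:
$$
M^\eta=W_j^\eta R_\lambda W_j^{-\eta}:\mathcal T_n\to L^2(\mathbb T).
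$$
The second lives on a box $V=\{1,\dots,L\}^d$. It is the $V\times V$ matrix $H^\eta$ whose row $x$ is
$$
\lambda\delta_x+\sum_zp_z(x\cdot\omega+i\eta)(\delta_x-\delta_{x+z}),\tag{2.3}
$$
where $\delta_y=0$ for $y\notin V$. The next lemma, of Szegő type, says that both have the same regularized determinant per degree of freedom.

**Lemma 2.6.** For $|\eta|\le h/2$ and $\delta>0$ there are numbers $F_{\eta,\lambda}(\delta)=F_{-\eta,\lambda}(\delta)$ such that
$$
\lim_{L\to\infty}\frac1{|V|}\log\det\big((H^\eta)^*H^\eta+\delta\big)=F_{\eta,\lambda}(\delta)
=\lim_{n\to\infty}\frac1{2n}\log\det\big((M^\eta)^*M^\eta+\delta\big).
$$
The second limit is uniform in $\lambda\in(0,1]$ and $|j|\le n$.

### Strategy to prove the main result

We want to solve $A\chi=f-\text{const}$ for analytic $f$. There is no spectral gap, since $\|Ae_k\|_2$ is arbitrarily small for suitable $k\neq0$. Doeblin's argument survives in a weaker form: the chain reaches any arc of length $1/n$ in expected time at most $e^{Cn^\sigma}$. On such an arc, a trigonometric polynomial of degree much smaller than $n$ is almost constant. Because $\sigma<1$, this shows that small singular values change the determinant of $(M^0)^*M^0$ only by a factor $e^{o(n)}$.

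In physical space, the minors of $H^\eta$ are sums over spanning forests. This gives an upper bound for the determinant at complex phases, with a loss $e^{C\eta^2}$ per site. Lemma 2.6 transfers the bound to Fourier space. Together, the two bounds show that $R_\lambda$ can be inverted in the weighted norm at a cost $e^{C\eta^2n}$, while the weight gains $e^{c\eta n}$. For small $\eta$ the gain wins, and the Fourier coefficients of the resolvent decay exponentially, uniformly in $\lambda$.

## 3 A quantitative maximum principle

In this section we bound the small singular values of $R_\lambda$ on $\mathcal T_n$. For an arc $S$, let $N_S=\inf\{k\ge0:\Theta_k\in S\}$.

**Lemma 3.1.** Let $S$ have length $\epsilon\le1/2$ and let $f$ be continuous. Then
$$
\sup_\theta\big|f(\theta)-\mathbb E_\theta f(\Theta_{N_S})\big|\le e^{C\epsilon^{-\sigma}}\|Af\|_\infty,\tag{3.1}
$$
$$
\|f\|_2\le\sup_S|f|+e^{C\epsilon^{-\sigma}}\|(\lambda+A)f\|_2.\tag{3.2}
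$$

*Proof.* By Lemma 2.2 and (A2), there is an integer $\ell\le C\epsilon^{-\sigma}$ such that $\mathbb P_\theta(N_S\le\ell)\ge\kappa^\ell$ for all $\theta$. Hence
$$
\mathbb P_\theta(N_S>k)\le(1-\kappa^\ell)^{\lfloor k/\ell\rfloor},\qquad\mathbb E_\theta N_S\le\ell\kappa^{-\ell}.
$$
With $g=(\lambda+A)f$, optional stopping gives
$$
f(\theta)=\mathbb E_\theta\big[(1+\lambda)^{-N_S}f(\Theta_{N_S})\big]+\sum_{k\ge0}(1+\lambda)^{-k-1}\mathbb E_\theta\big[g(\Theta_k);k<N_S\big].
$$
This identity also holds for $\lambda=0$, which proves (3.1).

Translations preserve $\|\cdot\|_2$. Thus the $L^2$ norm of the series is at most
$$
\|g\|_2\sum_{k\ge0}\sum_{z}\sup_\theta\mathbb P_\theta(Z_k-Z_0=z)^{1/2}\,\mathbb P_\theta(N_S>k)^{1/2}.
$$
By (A1), $\mathbb P_\theta(Z_k-Z_0=z)\le\min(1,C^ke^{-c|z|})$. The double sum is therefore at most
$$
C\sum_k(1+k)^d(1-\kappa^\ell)^{\lfloor k/\ell\rfloor/2}\le C(\ell\kappa^{-\ell})^{d+1}.
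$$
This proves (3.2). ∎

**Proposition 3.2.** Let $s_1\le\dots\le s_{2n}$ be the singular values of $R_\lambda:\mathcal T_n\to L^2(\mathbb T)$. For all large $n$ and $u$, uniformly in $\lambda$,
$$
s_1\ge e^{-Cn^\sigma},\qquad\mathcal N(u):=\#\{i:s_i<e^{-u}\}\le C\big(nu^{-1/\sigma}+\log n\big).\tag{3.3}
$$
Consequently there is a function $\vartheta$ with $\vartheta(\delta)\to0$ as $\delta\to0$ such that, for each small $\delta>0$ and uniformly in $\lambda$,
$$
\log\det\big((M^0)^*M^0\big)\ge2nF_{0,\lambda}(\delta)-n\vartheta(\delta)-o(n).\tag{3.4}
$$

*Proof.* We start with $s_1$. Let $f\in\mathcal T_n$ and $g=R_\lambda f$, so that $(\lambda+A)f=g+g_0$ for a constant $g_0$. The operator $\lambda(\lambda+A)^{-1}$ is a contraction in the supremum norm and preserves constants. Integrating the identity $\lambda f=g_0+\lambda(\lambda+A)^{-1}g$ gives $|g_0|\le\|g\|_\infty$. The same identity then gives $\|\lambda f\|_\infty\le2\|g\|_\infty$. Hence $\|Af\|_\infty\le4\|g\|_\infty$.

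Take an arc $S$ of length $1/(8\pi n)$ and a point $\theta_0\in S$. Bernstein's inequality gives $|f-f(\theta_0)|\le\frac14\|f\|_\infty$ on $S$. Since $f$ has mean zero, (3.1) yields
$$
\|f\|_\infty\le2\|f-f(\theta_0)\|_\infty\le\tfrac12\|f\|_\infty+e^{Cn^\sigma}\|g\|_\infty.
$$
Splitting the Fourier series of $g$ at $|k|=2n$ and using (2.2), we find
$$
\|g\|_\infty\le2\sqrt n\,\|g\|_2+Ce^{-2\pi hn}\|f\|_2.
$$
As $\sigma<1$, the last term can be absorbed for large $n$. This proves the bound on $s_1$.

Next, choose $\epsilon$ so that the constant in (3.2) equals $e^u/2$. Then $\epsilon\le Cu^{-1/\sigma}$. Let $S$ be an arc of length $\epsilon$ and put
$$
r=\big\lceil\max\big(2\pi e^2n\epsilon,\ \log(2\sqrt{2n})\big)\big\rceil.
$$
Consider the functions $f\in\mathcal T_n$ that vanish to order $r$ at a fixed point of $S$ and satisfy $\int(\lambda+A)f=0$. They form a subspace of codimension at most $r+1$. For such $f$, Taylor's formula and $r!\ge(r/e)^r$ give
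$$
\sup_S|f|\le\frac{(2\pi n\epsilon)^r}{r!}\sqrt{2n}\,\|f\|_2\le\tfrac12\|f\|_2.
$$
By (3.2), $\|R_\lambda f\|_2\ge e^{-u}\|f\|_2$ on this subspace. The min–max principle gives $\mathcal N(u)\le r+1$, and (3.3) follows.

Finally, let $u=\frac14\log(1/\delta)$. If $s_i\ge e^{-u}$, then $\log(1+\delta/s_i^2)\le\sqrt\delta$. Otherwise $\log(1+\delta/s_i^2)\le3\log(1/s_i)$. By (3.3),
$$
\sum_{s_i<e^{-u}}\log\frac1{s_i}=u\,\mathcal N(u)+\int_u^\infty\mathcal N(w)\,dw\le Cnu^{1-1/\sigma}+C(u+n^\sigma)\log n.
$$
Thus $\sum_i\log(1+\delta/s_i^2)\le n\vartheta(\delta)+o(n)$ with $\vartheta(\delta)=2\sqrt\delta+Cu^{1-1/\sigma}$. The left-hand side equals $\log\det((M^0)^*M^0+\delta)-\log\det((M^0)^*M^0)$, so Lemma 2.6 gives (3.4). ∎

## 4 Spanning forests and complex phases

We now bound the determinants at complex phases from above. For $I,J\subset V$ with $|I|=|J|$, let $H^\eta[I,J]$ be the determinant of $H^\eta$ after deleting the rows in $I$ and the columns in $J$. Put
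$$
K_1=2K\log\frac{1+\sum_zm_z}{\kappa}>0.
$$

**Lemma 4.1.** For $|\eta|\le h/2$ and all such $I,J$,
$$
|H^\eta[I,J]|\le e^{K_1\eta^2|V|/2}\,H^0[I,I].
$$

*Proof.* We expand the determinant by multilinearity in the rows (2.3). A term of the expansion chooses an arrow at each $x\in V\setminus I$. The arrow either points to a cemetery, with weight $\lambda$, or to some $x+z$, with weight $p_z(x\cdot\omega+i\eta)$. The product $w_\eta(\mathsf F)$ of the weights of a choice $\mathsf F$ is multiplied by the determinant of a matrix with rows $\delta_x$ or $\delta_x-\delta_{x+z}$, restricted to the columns outside $J$.

Each row of this matrix has at most one entry $1$, at most one entry $-1$, and zeros elsewhere. Such a matrix has determinant $0$ or $\pm1$. If the arrows contain a cycle, the rows along the cycle sum to zero and the determinant vanishes. If there is no cycle and $J=I$, a suitable ordering of the vertices makes the matrix triangular with unit diagonal. With $\mathcal F$ the set of choices without cycles, we obtain
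$$
H^0[I,I]=\sum_{\mathsf F\in\mathcal F}w_0(\mathsf F),\qquad|H^\eta[I,J]|\le\sum_{\mathsf F\in\mathcal F}|w_\eta(\mathsf F)|.
$$

Let $s=K\eta^2$, and define $w_m$ like $w_0$, with $m_z$ in place of $p_z$. By (A3), $|w_\eta|\le w_0^{1-s}w_m^s$. Hölder's inequality gives
$$
|H^\eta[I,J]|\le H^0[I,I]^{1-s}\Big(1+\sum_zm_z\Big)^{s|V|}.
$$
The choice in which every arrow is $x\to x+\mathbf e_1$ has no cycle. Hence $H^0[I,I]\ge\kappa^{|V|}$ by (A2), and the claim follows. ∎

**Proposition 4.2.** For $|\eta|\le h/2$ and $\delta>0$,
$$
F_{\eta,\lambda}(\delta^2)\le F_{0,\lambda}(\delta)+\delta+K_1\eta^2.
$$

*Proof.* Write $N=|V|$. Expansion in principal minors and the Cauchy–Binet formula give
$$
\det\big((H^\eta)^*H^\eta+\delta^2\big)=\sum_{|I|=|J|}\delta^{2|I|}\,|H^\eta[I,J]|^2.
$$
By Lemma 4.1 and the inequality $\binom Nr\delta^r\le(1+\delta)^N$, this is at most
$$
e^{K_1\eta^2N}(1+\delta)^N\sum_I\delta^{|I|}H^0[I,I]^2\le e^{K_1\eta^2N}(1+\delta)^N\det\big((H^0)^*H^0+\delta\big).
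$$
Take logarithms, divide by $N$ and apply Lemma 2.6. ∎

## 5 The resolvent equation in weighted spaces

This section combines Propositions 3.2 and 4.2. The outcome is exponential decay in Fourier space for solutions of the resolvent equation, uniformly in $\lambda$.

**Theorem 5.1.** For each $\eta\in(0,h/2]$ there is $n_0$ such that, for all $n\ge n_0$, $|j|\le n$, $\lambda\in(0,1]$ and $f\in\mathcal T_n$,
$$
\|W_j^\eta f\|_2\le e^{3K_1\eta^2n}\,\|W_j^\eta R_\lambda f\|_2.
$$

*Proof.* We have to show that the smallest singular value $s$ of $M^\eta$ is at least $e^{-3K_1\eta^2n}$. For a linear map $M$ on $\mathcal T_n$, let $\operatorname{vol}M=\det(M^*M)^{1/2}$ be the product of its singular values.

On $\mathcal T_n$ we have $(M^0)^*M^0=W_j^\eta(M^\eta)^*M^{-\eta}W_j^{-\eta}$. The Cauchy–Schwarz inequality in the top exterior power therefore gives
$$
\det\big((M^0)^*M^0\big)=\det\big((M^\eta)^*M^{-\eta}\big)\le\operatorname{vol}M^\eta\cdot\operatorname{vol}M^{-\eta}.
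$$
For every $\delta>0$,
$$
\operatorname{vol}M^\eta\le\frac s\delta\det\big((M^\eta)^*M^\eta+\delta^2\big)^{1/2},\qquad
\operatorname{vol}M^{-\eta}\le\det\big((M^{-\eta})^*M^{-\eta}+\delta^2\big)^{1/2}.
$$
We take logarithms and use (3.4), Lemma 2.6 and Proposition 4.2:
$$
\log\frac s\delta\ge2nF_{0,\lambda}(\delta)-n\vartheta(\delta)-2nF_{\eta,\lambda}(\delta^2)-o(n)
\ge-n\big(2K_1\eta^2+2\delta+\vartheta(\delta)\big)-o(n).
$$
The error is uniform in $j$ and $\lambda$. Choose $\delta$ with $2\delta+\vartheta(\delta)\le K_1\eta^2/2$, and then take $n$ large. ∎

For $k\ne0$, the function $(\lambda+A)^{-1}e_k$ is continuous. Let $\psi_\lambda^k$ be this function minus its mean, so that $R_\lambda\psi^k_\lambda=e_k$.

**Corollary 5.2.** Let $0<\eta\le\min(h/2,1/(12K_1))$. There is $C=C(\eta)$ such that $\psi=\psi_\lambda^k$ satisfies, for all $k\neq0$ and $\lambda\in(0,1]$,
$$
\|\psi\|_2\le Ce^{\eta|k|/2},\qquad|\hat\psi(j)|\le Ce^{-\eta|j|+2\eta|k|}\quad\text{for all }j,\tag{5.1}
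$$
$$
|\hat\psi(j)|\le Ce^{-\eta|k|}\quad\text{for }|j|\le|k|/2.\tag{5.2}
$$

*Proof.* Let $j\neq0$ and $n\ge\max(n_0,2|j|)$, and let $f$ be the projection of $\psi$ onto $\mathcal T_n$. Then $R_\lambda f=e_k-R_\lambda(\psi-f)$. By (2.2), the operator $W_j^\eta R_\lambda W_j^{-\eta}$ is bounded uniformly in $j$ and $\lambda$. Moreover, $\|W_j^\eta(\psi-f)\|_2\le e^{-\pi\eta n}\|\psi\|_2$. Since $|\hat\psi(j)|\le\|W_j^\eta f\|_2$ and $3K_1\eta^2\le\eta/4$, Theorem 5.1 gives
$$
|\hat\psi(j)|\le e^{\eta n/4}e^{-2\pi\eta|j-k|}+Ce^{-2\eta n}\|\psi\|_2.\tag{5.3}
$$

First take $n=\max(n_1,2|j|)$, with $n_1\ge n_0$ so large that $\sum_jC^2e^{-4\eta\max(n_1,2|j|)}\le1/4$. Taking $\ell^2$ norms in $j$, we get
$$
\|\psi\|_2\le C\Big(\sum_je^{\eta|j|-4\pi\eta|j-k|}\Big)^{1/2}+\tfrac12\|\psi\|_2.
$$
As $\|\psi\|_2<\infty$, this proves the first bound in (5.1). Inserting it into (5.3), with the same $n$, gives
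$$
|\hat\psi(j)|\le Ce^{\eta|j|/2-2\pi\eta|j-k|}+Ce^{-4\eta|j|+\eta|k|/2}.
$$
This implies the second bound, because $2\pi|j-k|\ge\frac32(|j|-|k|)$.

For $|k|\ge n_0$ and $|j|\le|k|/2$, we take $n=|k|$ in (5.3) and obtain (5.2). For $|k|<n_0$, (5.2) follows from (5.1). ∎

## 6 The invariant density and the Poisson equation

We now let $\lambda$ tend to zero. This gives the invariant measure of $(\Theta_k)$, which for (1.1) is the environment seen from the walk, and then the correctors.

Fix $\eta$ as in Corollary 5.2. By (5.1), $\psi_\lambda^k$ converges uniformly along a sequence $\lambda\to0$. The limit $\psi^k$ satisfies (5.1), (5.2) and, for some constant $c_k$,
$$
A\psi^k=e_k-c_k.\tag{6.1}
$$

**Theorem 6.1.** The chain $(\Theta_k)$ has exactly one invariant probability measure $\mu$. It has a real analytic density $\rho$ with $\min_{\mathbb T}\rho>0$.

*Proof.* An invariant probability measure exists because $P$ is Feller and $\mathbb T$ is compact. If $\mu$ is any such measure, then (6.1) gives $\int e_k\,d\mu=c_k$ for all $k\ne0$. This proves uniqueness.

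Integrating (6.1) against Lebesgue measure gives $c_k=-\sum_jA_{0j}\hat\psi^k(j)$. We split the sum at $|j|=|k|/2$ and use (2.2), (5.2) and (5.1):
$$
|c_k|\le Ce^{-\eta|k|}+Ce^{-\pi h|k|}e^{\eta|k|/2}\le Ce^{-\eta|k|}.
$$
Thus $\mu$ has an analytic density $\rho\ge0$. By invariance and (A2),
$$
\rho(\theta)=\sum_z(p_z\rho)(\theta-z\cdot\omega)\ge\kappa\,\rho(\theta\pm\omega_i).
$$
A zero of $\rho$ would therefore propagate along a dense orbit. This is impossible, since $\rho$ is continuous and has integral one. ∎

We write $\langle f\rangle=\int f\,d\mu$.

**Theorem 6.2.** For every real analytic $f:\mathbb T\to\mathbb R$ there is a real analytic $\chi:\mathbb T\to\mathbb R$ with
$$
A\chi=f-\langle f\rangle.
$$

*Proof.* Choose $\eta$ in Corollary 5.2 so small that $|\hat f(k)|\le Ce^{-3\eta|k|}$. By (5.1), the series $\chi=\sum_{k\ne0}\hat f(k)\psi^k$ converges uniformly and $|\hat\chi(j)|\le Ce^{-\eta|j|}$. By (6.1) and $c_k=\langle e_k\rangle$, it solves the equation. So does its real part. ∎

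## 7 Fluctuations in the random walk and diffusion case

In this section we prove (1.3) by the martingale decomposition of the periodic theory, and deduce the result for the PDE. We first record an ergodic theorem that is uniform in the phase.

**Lemma 7.1.** For real analytic $f$ and every $N\ge1$,
$$
\sup_\theta\mathbb E_\theta\max_{m\le N}\Big|\sum_{k<m}\big(f(\Theta_k)-\langle f\rangle\big)\Big|^2\le C_fN.
$$

*Proof.* With $\chi$ from Theorem 6.2, the sum equals
$$
\chi(\Theta_0)-\chi(\Theta_m)+\sum_{k<m}\big(\chi(\Theta_{k+1})-P\chi(\Theta_k)\big).
$$
The last term is a martingale with bounded increments, so Doob's inequality applies. ∎

The functions $\bar t=\sum_{z,t}t\,p_{z,t}$ and $\bar z=\sum_{z,t}z\,p_{z,t}$ are analytic by (A1). Put $v=\langle\bar z\rangle/\langle\bar t\rangle$. By Theorem 6.2, there is an analytic corrector $\chi:\mathbb T\to\mathbb R^d$ with $A\chi=\bar z-v\bar t$. Define
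$$
\xi_{z,t}(\theta)=z-tv+\chi(\theta+z\cdot\omega)-\chi(\theta),\qquad a=\sum_{z,t}p_{z,t}\,\xi_{z,t}\xi_{z,t}^{\mathsf T},\qquad D=\frac{\langle a\rangle}{\langle\bar t\rangle}.
$$

**Theorem 7.2.** Let Assumptions 2.1 and 2.3 hold. Let $X$ be the diffusion (1.2), or the walk (1.1) extended by $X_t=X_{\lfloor t\rfloor}$. Then $D$ is positive definite. For every phase and every starting point, $X_t/t\to v$ almost surely, and
$$
\Big(\frac1{\sqrt n}(X_{nt}-X_0-ntv)\Big)_{t\in[0,T]}\Rightarrow(\sqrt D\,B_t)_{t\in[0,T]}
$$
in the Skorokhod space as $n\to\infty$. The convergence in law also holds if the phase and the starting point depend on $n$.

*Proof.* Let $(Z_k,T_k)$ be the chain of Lemma 2.5. By the equation for $\chi$,
$$
Y_k=Z_k-Z_0-(T_k-T_0)v+\chi(\Theta_k)-\chi(\Theta_0)
$$
is a martingale. Its predictable covariation is $\sum_{i<k}a(\Theta_i)$, where $a$ is analytic. By Lemma 7.1, the covariation of $n^{-1/2}Y_{\lfloor nt\rfloor}$ converges in probability to $t\langle a\rangle$, and its jumps are $O(1/n)$. The increments of $Y$ have uniformly bounded fourth moments, so the largest jump of $n^{-1/2}Y_{\lfloor nt\rfloor}$ on a bounded interval tends to zero in $L^2$. These are the hypotheses of the martingale central limit theorem [EK, Theorem 7.1.4]. Hence
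$$
n^{-1/2}Y_{\lfloor n\,\cdot\rfloor}\Rightarrow\sqrt{\langle a\rangle}\,B.
$$

Let $k(t)=\max\{k:T_k\le t\}$, with $k(t)=0$ for $t<T_0$. Note that $k(t)\le t$. The process $T_m-T_0-\sum_{k<m}\bar t(\Theta_k)$ is a martingale whose increments have bounded variance. Together with Lemma 7.1 and the exponential tails of the gaps, this shows that $k(nt)/n\to t/\langle\bar t\rangle$ in probability, uniformly on $[0,T]$.

The gaps $T_{k+1}-T_k$, the time $T_0$ and the oscillations of $X$ on unit time intervals all have uniformly exponential tails. Since $\chi$ is bounded, it follows that
$$
\sup_{t\le N}\big|X_t-X_0-tv-Y_{k(t)}\big|\le C(\log N)^2\tag{7.1}
$$
with probability at least $1-CN^{-2}$. The invariance principle now follows by the time change $k(\cdot)$. All bounds used are uniform in the phase and the starting point. The law of large numbers follows from (7.1), the Borel–Cantelli lemma and the almost sure convergence $Y_k/k\to0$.

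It remains to show that $D$ is positive definite. The Lebesgue mean of $\xi_{z,t}$ is $z-tv$. For $u\in\mathbb R^d$, Theorem 6.1, (A2) and Jensen's inequality give
$$
u^{\mathsf T}\langle a\rangle u\ge\kappa\min\rho\sum_{i,\pm}\int_{\mathbb T}(u\cdot\xi_{\pm\mathbf e_i,t_0})^2
\ge\kappa\min\rho\sum_{i,\pm}\big(u\cdot(\pm\mathbf e_i-t_0v)\big)^2\ge2\kappa\min\rho\,|u|^2.
$$
∎

Write $b_\theta(x)=b(x,\theta+x\cdot\omega)$. For bounded and uniformly continuous $f$, let
$$
u^\varepsilon(t,x)=\mathbb E\big[f(\varepsilon X_{t/\varepsilon^2})\mid X_0=x/\varepsilon\big]
$$
be the probabilistic solution of
$$
\partial_tu^\varepsilon=\tfrac12\varsigma\varsigma^{\mathsf T}:\nabla^2u^\varepsilon+\varepsilon^{-1}b_\theta(x/\varepsilon)\cdot\nabla u^\varepsilon,\qquad u^\varepsilon(0,\cdot)=f.
$$

**Corollary 7.3.** Let $\bar u$ be the bounded solution of $\partial_t\bar u=\frac12D:\nabla^2\bar u$ with $\bar u(0,\cdot)=f$. Then
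$$
\lim_{\varepsilon\to0}\ \sup_{\theta\in\mathbb T,\ x\in\mathbb R^d,\ t\le T}\big|u^\varepsilon(t,x-tv/\varepsilon)-\bar u(t,x)\big|=0.
$$

*Proof.* With $X_0=x/\varepsilon-tv/\varepsilon^2$, we have
$$
u^\varepsilon(t,x-tv/\varepsilon)=\mathbb E f\big(x+\varepsilon(X_{t/\varepsilon^2}-X_0-tv/\varepsilon^2)\big).
$$
Take any sequence of parameters $(\varepsilon,\theta,x,t)$ with $\varepsilon\to0$ and $t$ convergent, and apply Theorem 7.2 with $n=\varepsilon^{-2}$. The functions $f(x+\cdot)$ are uniformly bounded and equicontinuous, so the difference tends to zero along the sequence. ∎

**Remark 7.4 (Drifts with $d+1$ frequencies).** Consider Brownian motion with drift $G(k_1\cdot x,\dots,k_{d+1}\cdot x)$, where $G:\mathbb T^{d+1}\to\mathbb R^d$ is analytic and $k_1,\dots,k_d$ form a basis. Write $k_{d+1}=\sum_{j\le d}\omega_jk_j$. In the coordinates $y_j=k_j\cdot x$, $j\le d$, the equation has the form (1.2). For $d\ge2$ and almost all wave vectors, $\omega$ satisfies Assumption 2.1. This covers the example in the introduction.

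**Remark 7.5 (What remains open).** Our proof is restricted to one phase. For phases in $\mathbb T^m$, the Fourier window contains of order $n^m$ modes. The loss in Theorem 5.1 would then be of order $\eta^2n^m$, against a gain of order $\eta n$. We do not know whether the result holds for $m\ge2$, for coefficients that are only smooth, or for Diophantine exponents $\tau\ge1$.

## A Appendix

*Proof of Lemma 2.2.* Choose an integer $r$ with $\sigma:=\tau+1/r<1$. Let $\varphi\ge0$ be smooth and supported in $S$, with $\int\varphi=1$ and $|\hat\varphi(k)|\le C(1+\epsilon|k|)^{-r-2}$. Let $\xi$ be the sum of $r$ independent uniform points of $\{1,\dots,L\}^d$. Summing geometric series, we obtain for $k\neq0$
$$
|\mathbb E\,e_k(\xi\cdot\omega)|\le\big(2L\max_i\|k\omega_i\|_{\mathbb T}\big)^{-r}\le C|k|^{\tau r}L^{-r}.
$$
Hence $\mathbb E\,\varphi(\theta+\xi\cdot\omega)\ge1-C\epsilon^{-\tau r-1}L^{-r}$. This is positive once $L$ is a large multiple of $\epsilon^{-\sigma}$. Some value of $\xi$ then has the required property. ∎

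*Proof of Lemma 2.5.* For the walk, take $p_{z,1}=p_z$ and $t_0=1$. Conditions (A1) and (A2) are clear. For $z\in\mathcal E$, the function $\log p_z$ is holomorphic near the real axis and real on it. The first-order term of $\log p_z(\theta+i\eta)$ in $\eta$ is thus imaginary, and $|p_z(\theta+i\eta)|\le p_z(\theta)e^{K\eta^2}$ for small $\eta$. This gives (A3) with $m_z=3\cdot\mathbf 1_{\mathcal E}(z)$.

We treat the diffusion in three steps.

*Step 1: regeneration.* Let $Q_\theta$ be the transition operator at time one and $q_\theta(x,y)$ its density. For a constant elliptic diffusion matrix and a bounded measurable drift, the density has Gaussian lower bounds that depend on the drift only through its supremum norm [Ar]. So there is $c_0\in(0,1]$ with $q_\theta(x,y)\ge c_0$ whenever $|x-y|_\infty\le2$.

Put $c_1=c_0/2$ and $\mathsf C_z=z+[0,1)^d$. Given the path, mark each integer time $l\ge1$ independently with probability
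$$
r_l=\frac{c_1\mathbf 1\{\lfloor X_{l-1}\rfloor=\lfloor X_l\rfloor\}}{q_\theta(X_{l-1},X_l)}\le\frac12.
$$
Given the path and the marks up to time $l-1$, time $l$ is marked with probability $c_1$. If it is marked, then $X_l$ is uniform on the cell containing $X_{l-1}$.

Let $T_0<T_1<\dots$ be the marked times. We have $b_\theta(x+z)=b_{\theta+z\cdot\omega}(x)$ for $z\in\mathbb Z^d$. Therefore (2.1) holds with
$$
p_{z,t}(\theta)=c_1\int_{\mathsf C_0}(Q_\theta-Q^{\rm reg})^{t-1}\mathbf 1_{\mathsf C_z}(x)\,dx,\qquad Q^{\rm reg}f(x)=c_1\int_{\mathsf C_{\lfloor x\rfloor}}f.\tag{A.1}
$$
In particular $p_{\pm\mathbf e_i,2}\ge c_0c_1$, which is (A2) with $t_0=2$.

*Step 2: complex phases.* Girsanov's formula with the complex drift $b_\zeta$ extends $Q_\theta$ to a holomorphic family $Q_\zeta$ of bounded operators on bounded Borel functions. Thus (A.1) defines holomorphic functions $p_{z,t}(\zeta)$.

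Fix $\zeta=\theta+i\eta$ with $\eta\ne0$ small, and work under the law of the diffusion with real phase $\theta$. Put $\beta_s=\varsigma^{-1}(b_\zeta-b_\theta)(X_s)$ and define real variables $w_l,\varphi_l$ by
$$
w_l+i\varphi_l=\int_{l-1}^l\beta_s\cdot dB_s-\frac12\int_{l-1}^l\beta_s\cdot\beta_s\,ds,
$$
where the dot product is bilinear. With $\Gamma_l=e^{w_l+i\varphi_l}$, we have
$$
(Q_\zeta-Q^{\rm reg})f(x)=\mathbb E_x[(\Gamma_1-r_1)f(X_1)].
$$

Since $b$ is real on the real axis, $|\operatorname{Re}\beta|\le C\eta^2$ and $|\operatorname{Im}\beta|\le C|\eta|$. Thus $w_l/\eta^2$ and $\varphi_l/\eta$ are stochastic integrals with bounded integrands, plus bounded terms. The variable $G_l=\eta^{-2}(|w_l|+\varphi_l^2)$ therefore has an exponential moment that is uniform in $x,\theta,\eta$. As $\mathbb E_xr_1=c_1$, there is $s_0>0$ with
$$
\mathbb E_x\big[(1-r_1)e^{s_0(G_1+|X_1-x|)}\big]\le1-c_1/2.\tag{A.2}
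$$
For $r\in[0,\frac12]$ we have $|e^w-r|\le(1-r)e^{2|w|}$ and $r\le2(1-r)^2$. Hence
$$
|e^{w+i\varphi}-r|^2=(e^w-r)^2+2re^w(1-\cos\varphi)\le(1-r)^2e^{4|w|+2\varphi^2},
$$
and so
$$
|\Gamma_l-r_l|\le(1-r_l)e^{2\eta^2G_l}.\tag{A.3}
$$

*Step 3: verification of (A1) and (A3).* For $s\ge0$, set
$$
\Phi_{z,t}(s)=c_1\int_{\mathsf C_0}\mathbb E_x\Big[\mathbf 1_{\mathsf C_z}(X_{t-1})\prod_{l=1}^{t-1}(1-r_l)e^{sG_l}\Big]dx.
$$
Then $\Phi_{z,t}(0)=p_{z,t}(\theta)$. The Markov property and (A.3) give $|p_{z,t}(\zeta)|\le\Phi_{z,t}(2\eta^2)$. On the event in the expectation, $|X_{t-1}-X_0|\ge|z|-\sqrt d$. By (A.2),
$$
\Phi_{z,t}(s_0)\le c_1(1-c_1/2)^{t-1}e^{-s_0(|z|-\sqrt d)}.
$$
Take $K=2/s_0$ and $h$ small, with $Kh^2\le1/2$. Then (A1) follows because $\Phi_{z,t}$ is increasing. Hölder's inequality gives
$$
|p_z(\zeta)|\le\sum_t\Phi_{z,t}(2\eta^2)\le p_z(\theta)^{1-K\eta^2}\Big(\sum_t\Phi_{z,t}(s_0)\Big)^{K\eta^2}.
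$$
This is (A3) with $m_z=2e^{-s_0(|z|-\sqrt d)}$. ∎

*Proof of Lemma 2.6.* Consider sums $G=\sum_zf_zU_z$ with continuous $f_z$ and $\sum_z\|f_z\|_\infty<\infty$. They form a $*$-algebra containing $\lambda+A_\eta$. This algebra acts on $L^2(\mathbb T)$, and also on $\ell^2(\mathbb Z^d)$ by
$$
(Gu)(x)=\sum_zf_z(x\cdot\omega)u(x+z).
$$
Put $\operatorname{Tr}G=\int f_0$, and for $m\ge0$ let
$$
G_{m,\eta}=\big((\lambda+A_\eta)^*(\lambda+A_\eta)\big)^m.
$$
We compare moments using the following elementary fact. In a product of a fixed number of uniformly bounded operators, one of which has rank $O(N)$, changing a factor by $o(\sqrt N)$ in Hilbert–Schmidt norm changes the trace by $o(N)$.

The matrix $H^\eta$ is the compression of $\lambda+A_\eta$ to $V$. By (A1), the entries connecting $V$ with its complement have Hilbert–Schmidt norm $o(\sqrt{|V|})$. Hence
$$
\operatorname{tr}\big((H^\eta)^*H^\eta\big)^m=\sum_{x\in V}(G_{m,\eta})_{xx}+o(|V|)=|V|\operatorname{Tr}G_{m,\eta}+o(|V|),
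$$
where the last step is Weyl's equidistribution theorem. The spectra are uniformly bounded. So the empirical spectral measures of $(H^\eta)^*H^\eta$ converge to a compactly supported measure $\nu_{\eta,\lambda}$ on $[0,\infty)$ with moments $\operatorname{Tr}G_{m,\eta}$. Since $H^{-\eta}=\overline{H^\eta}$, we have $\nu_{-\eta,\lambda}=\nu_{\eta,\lambda}$. The first limit follows with
$$
F_{\eta,\lambda}(\delta)=\int\log(s+\delta)\,\nu_{\eta,\lambda}(ds).
$$

For the second limit, split $\{1\le|k|\le n\}$ into at most three intervals $I$, each contained in $\{k\ge j\}$ or in $\{k<j\}$. By (2.2), the block $I\times I$ of $M^\eta$ is the corresponding block of $\lambda+A_\eta$ or of $\lambda+A_{-\eta}$. The entries of all these operators are bounded by $Ce^{-\pi h|k-l|}$. Those connecting an interval with its complement therefore have Hilbert–Schmidt norm $O(1)$. It follows that
$$
\operatorname{tr}\big((M^\eta)^*M^\eta\big)^m=\sum_I\sum_{k\in I}(G_{m,\pm\eta})_{kk}+o(n),
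$$
where the sign depends on $I$.

For $G=\sum_zf_zU_z$, the diagonal Fourier entries are $G_{kk}=\sum_z\hat f_z(0)e^{2\pi ikz\cdot\omega}$. By rational independence and dominated convergence,
$$
\Big|\sum_{k\in I}G_{kk}-|I|\operatorname{Tr}G\Big|\le\sum_{z\ne0}\|f_z\|_\infty\min\big(n,\|z\cdot\omega\|_{\mathbb T}^{-1}\big)=o(n).
$$
Thus the normalized moments converge to those of $\nu_{\eta,\lambda}$. The errors are uniform in $j$. They are also uniform in $\lambda$, because $G_{m,\pm\eta}$ is a polynomial in $\lambda$. Approximating $\log(s+\delta)$ uniformly by polynomials on a fixed compact interval completes the proof. ∎
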